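\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\topic}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\ff}{{\bf f}}\newcommand{\fg}{{\bf g}}
\newcommand{\N}{\mathfrak N}\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fc}{\mathfrak c}\newcommand{\fl}{\mathfrak l}\newcommand{\fL}{\mathfrak L}
\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}
\newcommand{\Q}{{\bf Q}}\newcommand{\Z}{{\bf Z}}\newcommand{\A}{{\bf A}}
\newcommand{\bchi}{\boldsymbol\chi}\newcommand{\sT}{\mathsf T}
\newcommand{\Nm}{\mathrm N}\newcommand{\e}{{\bf e}}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Her}{Her}
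\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\cha}{char}

\begin{document}

\title[The dihedral main conjecture at every ordinary prime]{The dihedral main conjecture for Hilbert modular eigenforms at every ordinary prime, up to $\mu$-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove both divisibilities of the definite dihedral (anticyclotomic) main conjecture, after inverting $p$, for ordinary Hilbert newforms of parallel weight two. The prime $p$ is arbitrary and may ramify in the totally real field. The primes above it may be inert in the CM field. Nothing is assumed about the residual Galois representation. The proof combines Klingen Eisenstein congruences on $U(2,2)$ with a tame deformation of the anticyclotomic character.
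\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a CM quadratic extension of a totally real field $F$ of degree $d$, and let $p$ be any prime. Let $\ff$ be a cuspidal Hilbert newform over $F$ of parallel weight $2$, level $\N$ and trivial character, with automorphic representation $\pi$. Fix an isomorphism ${\bf C}\cong\overline\Q_p$ and a large finite extension $L$ of $\Q_p$, with integers $\cO$ and uniformizer $\varpi$. Let $V$ be the two-dimensional $L$-representation of $G_F$ attached to $\ff$ whose determinant is the cyclotomic character $\epsilon$. Let $\sT\subset V$ be any stable lattice.

\begin{hypothesis}\label{hyp}~
\begin{itemize}
\item[(i)] For each $v\mid p$, $\ord_v(\N)\le1$ and $a_v(\ff)$ is a $p$-adic unit.
\item[(ii)] The discriminant $d_{K/F}$ is prime to $p\N$. The prime-to-$p$ part of $\N$ is $\N^+\N^-$, where the primes dividing $\N^+$ split in $K$, and $\N^-$ is a product of distinct inert primes whose number is congruent to $d$ modulo $2$.
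\item[(iii)] The form $\ff$ has no CM, and some element of $G_F\smallsetminus G_K$ has eigenvalues $\lambda_1,\lambda_2$ on $V$ with $\lambda_1^2=1\ne\lambda_2^2$.
\end{itemize}
\end{hypothesis}

Condition (iii) is automatic if $\N^-\neq\cO_F$, and in particular if $d$ is odd: take a Frobenius element at a prime dividing $\N^-$. By Serre's open image theorem it also holds if $\ff$ comes from an elliptic curve without CM.

Let $K_\infty$ be the anticyclotomic $\Z_p^d$-extension of $K$. Put $\Gamma=\Gal(K_\infty/K)$ and $\Lambda=\cO[[\Gamma]]$. Greenberg's Selmer group consists of the classes in $H^1(K_\infty,V/\sT)$ that are locally trivial away from $p$, and unramified modulo the ordinary line above $p$. Let $X(\ff,K_\infty)$ be its Pontryagin dual. Let $\mathcal L_p(\ff,K_\infty)=\theta_\ff\theta_\ff^*\in\Lambda$ be the $p$-adic $L$-function built from toric periods (see \S2). The main conjecture says that it generates the characteristic ideal of $X(\ff,K_\infty)$.

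\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}. Then $X(\ff,K_\infty)$ is $\Lambda$-torsion, and
\[
\big(\mathcal L_p(\ff,K_\infty)\big)=\cha_\Lambda X(\ff,K_\infty)\quad\text{in }\Lambda[1/p].
\]
Thus the main conjecture holds in $\Lambda$ if and only if the two $\mu$-invariants agree.
\end{theorem}

\topic{Remark on earlier work.}
Van Order \cite[Theorem 1.2]{VO}, extending Bertolini--Darmon \cite{BD}, Pollack--Weston \cite{PW} and Longo \cite{Lo}, proves the inclusion $\subseteq$ in $\Lambda$. She assumes that $p$ is odd with a single prime $\mathfrak p$ above it, so that her field $K_{\mathfrak p^\infty}$ is our $K_\infty$. She also assumes that $\N^-\ne\cO_F$, that the residual image contains $\mathrm{SL}_2({\bf F}_p)$, that $F$ is linearly disjoint from $\Q(\zeta_p)$, and that multiplicity one and Ihara's lemma hold. Her setting is therefore covered by Theorem \ref{main}. Later work on the same inclusion \cite{Wang,MS,Xie} removes the assumption of Ihara's lemma, but keeps residual hypotheses.

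The opposite inclusion comes from the Eisenstein congruences of Skinner--Urban \cite{SU} and Wan \cite{Wan}. There $p$ is odd, unramified in $F$ and split in $K/F$, and the residual representation is irreducible and $p$-distinguished. For $F=\Q$, further equalities are deduced from these theorems in \cite{BLV,BCS,Sw}, again under residual hypotheses. Theorem \ref{main} allows $p=2$, Eisenstein and anomalous primes, any ramification of $p$ in $F$, and primes above $p$ that are inert in $K$.

\topic{Remark on $\mu$-invariants.}
We do not prove that the $\mu$-invariants agree in general. At an Eisenstein prime such a statement would depend on the choice of $\sT$. Where they are known, we get the whole conjecture.

\begin{corollary}\label{integral}
Assume Hypothesis \ref{hyp}, that $\N$ is prime to $p$, and the conditions $(\mathrm{CR}^+)$, $(\mathrm{PO})$ and $(\mathfrak n^+\text{-}\mathrm{DT})$ of \cite{Wang,Xie}. Then, for each $\mathfrak p\mid p$, the main conjecture over $K_{\mathfrak p^\infty}$ holds integrally.
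\end{corollary}

\topic{Application to central values.}
We also obtain a rank zero converse theorem.

\begin{corollary}\label{converse}
Assume Hypothesis \ref{hyp} and that $\N$ is prime to $p$. For a finite order character $\chi$ of $\Gamma$, we have $L(\frac12,\pi_K\otimes\chi)=0$ if and only if $H^1_f(K,V\otimes\chi)\ne0$.
\end{corollary}

\topic{Strategy.}
Let $\Delta_\ff$ be the characteristic element. We first prove that $\theta_\ff^2$ divides $\theta_\fg\Delta_\ff$ for any auxiliary form $\fg$, and likewise after any tame twist. As in \cite{SU,Wan}, we use Klingen Eisenstein series on $U(2,2)$. We do not interpolate them. Instead we bound their denominators in a fixed large weight by a Bessel period of the kind studied in \cite{GPSR,JZ}, and let the weight tend to $2$.

We then patch the tame twists into one new variable, in the manner of Taylor--Wiles (compare \cite{Sw}). The tame primes are chosen, as in Kolyvagin's method, to detect the Selmer group. The norm relations of the theta elements then force equality. The idea that lower bounds over tame extensions can replace an Euler system goes back to the Euler system of Gauss sums; see \cite{Ku}. A last step uses quadratic base change, a device also used in \cite{BCS}.

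The only Euler system input is a theorem of Nekov\'a\v r, which gives the torsion property. The Galois representations of Theorem \ref{galois} come from Mok's classification \cite{Mok}, and we inherit its standing reliance on the stabilization of the twisted trace formula.

\topic{Notations.}
For elements of a $\Z_p$-algebra $R$, the symbols $a\mid b$ and $a\sim b$ mean divisibility and association in $R[1/p]$. A \emph{prime of $\Lambda$} is a height one prime not containing $p$. We enlarge $L$ freely. Reciprocity maps send uniformizers to geometric Frobenius elements. A character of $\A_K^\times/K^\times$ is \emph{anticyclotomic} if it is trivial on $\A_F^\times$. We write $\bchi:G_K\to\Lambda^\times$ for the tautological character, $c$ for a complex conjugation, and $\cO_v$, $\varpi_v$, $q_v$ for the usual data at a prime $v$ of $F$.

Let $\chi$ vary over the finite order characters of $\Gamma$ that are ramified at every $v\mid p$. We write $G(\chi)\doteq H(\chi)$ if the two sides differ by a nonzero factor whose square depends only on the conductor of $\chi$.

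\section{$p$-adic $L$-functions}

\begin{lemma}\label{measures}
{\rm(a)} If $G,H$ are bounded ${\bf C}_p$-valued measures on $\Gamma$ with $G(\chi)\doteq H(\chi)$, then $G\in{\bf C}_p^\times H$.

{\rm(b)} If $a_i\to a\ne0$ and $b_i\to b$ in $\Lambda$, and $a_i\mid b_i$ for all $i$, then $a\mid b$.
\end{lemma}

\begin{proof}
(a) Bounded measures form a domain. Suppose a measure vanishes at all $\chi$ whose conductor is large at every $v\mid p$. It is killed by a product $\prod_v(\gamma_v-1)$ with $\gamma_v\ne1$ in the inertia group at $v$, so it is zero. In particular we may assume $GH\ne0$. For fixed $\chi_0$, the characters $\chi$ and $\chi\chi_0$ have the same conductor when it is large. Hence $G(\chi\chi_0)^2H(\chi)^2=G(\chi)^2H(\chi\chi_0)^2$ for such $\chi$, and so for all $\chi$. Now fix $\chi$ with $H(\chi)\neq0$ and vary $\chi_0$.

(b) For large $i$ we have $\mu(a_i)\le\mu(a)$, so $\varpi^{\mu(a)}b_i\in a_i\Lambda$. Use the compactness of $\Lambda$.
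\end{proof}

\topic{Theta elements.}
Let $D\supset K$ be the totally definite quaternion algebra of discriminant $\N^-$, with reduced norm $\Nm$. Suppose that $v\mid p$, or that $v\nmid\N$ splits in $K$. Identify $D_v=\mathrm{End}_{F_v}(K_v)$ with $M_2(F_v)$ by an $\cO_v$-basis of $\cO_{K,v}$ beginning with $1$. Put $\cO_{v,r}=\cO_v+\varpi_v^r\cO_{K,v}$, and let $B$ be the upper triangular Borel subgroup. For $r\ge1$ we have
\[
U_0(v^r)=\cO_{v,r}^\times B(\cO_v),\qquad K_v^\times\cap U_0(v^r)=\cO_{v,r}^\times .
\]

Let $\varphi$ be a nonzero $\cO$-valued vector in the Jacquet--Langlands transfer of $\pi$ to $D^\times$, chosen as follows. Away from $p$ it is new for an Eichler order of level $\N^+$ containing $\cO_K$. At $v\mid p$ it is the $U_0(v)$-fixed $U_v$-eigenvector with unit eigenvalue $\alpha_v$. Put $w_{v,r}=\left(\begin{smallmatrix}0&1\\-\varpi_v^r&0\end{smallmatrix}\right)$. For $r=(r_v)_{v\mid p}$ and a squarefree product $\fc$ of split primes not dividing $p\N$, set
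\[
\varphi_{r,\fc}=\prod_{v\mid p}\alpha_v^{-r_v}w_{v,r_v}\prod_{\fl\mid\fc}w_{\fl,1}\cdot\varphi,\qquad
\Theta_{\ff,\fc}=\varprojlim_r\sum_{t\in\mathcal G_{r,\fc}}\varphi_{r,\fc}(t)[t].
\]
Here $\mathcal G_{r,\fc}$ is the quotient of $\widehat K^\times/K^\times\widehat F^\times$ by the local units of the order of conductor $\fc\prod v^{r_v}$. For $\fl=\fL\overline\fL$, the definition of $T_\fl$ gives the norm relation
\begin{equation}\label{norm}
\Theta_{\ff,\fc\fl}\longmapsto\big(a_\fl(\ff)-[\fL]-[\overline\fL]\big)\Theta_{\ff,\fc}.
\end{equation}

A \emph{tame character} is a finite order anticyclotomic character $\psi$ whose conductor is such an ideal $\fc$. Put $\theta_{\ff,\psi}=(\psi\bchi)(\Theta_{\ff,\fc})\in\Lambda$ and $\theta_\ff=\theta_{\ff,1}$. Let $*$ be the involution of $\Lambda$ inverting $\Gamma$. The explicit Waldspurger formula \cite[Theorem 1.8]{CST} gives
\[
\theta_{\ff,\psi}(\chi)\,\theta_{\ff,\psi^{-1}}(\chi^{-1})\doteq L(\tfrac12,\pi_K\otimes\psi\chi).
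\]
By the usual Atkin--Lehner argument, the second factor is $\pm\psi\chi(x_0)$ times the first, for a fixed idele $x_0$. Hence $\mathcal L_p(\ff,K_\infty)\sim\theta_\ff^2$, and
\begin{equation}\label{wald}
\chi(x_0)\,\theta_{\ff,\psi}(\chi)^2\doteq L(\tfrac12,\pi_K\otimes\psi\chi).
\end{equation}

\topic{The $\mu$-invariant at tame level.}
The next lemma adapts an argument of Vatsal \cite{Va}.

\begin{lemma}\label{mu}
We have $\theta_\ff\ne0$. Moreover there is a finite set $S_1$ of primes with the following property. Let $\fc$ be prime to $S_1$. Let $\lambda$ be an anticyclotomic homomorphism to $\Z/p^m$, of conductor dividing $\fc$ and trivial on $K_v^\times$ for $v\in S_1$. Then the image of $\Theta_{\ff,\fc}$ in $\Lambda[\Z/p^m]$ lies in $\varpi^{\mu(\theta_\ff)}\Lambda[\Z/p^m]$.
\end{lemma}

\begin{proof}
Fix $v\mid p$. We use the following case of \cite[Corollary 2.10]{CV}. Let $t_1,\dots,t_s\in K_v^\times$ be distinct modulo $K^\times F_v^\times$, and let $H\subset\widehat D^\times$ be compact open. For large $n$, the set of tuples $(tt_iw_{v,n})_i$ with $t\in\widehat K^\times$ is a union of fibres of the reduced norm on $(D^\times\backslash\widehat D^\times/H)^s$.

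Let $\mathcal G=\varprojlim\mathcal G_{r,1}$, so that $\Gamma=\mathcal G/\mathcal G_{\rm tors}$. Lift each $\sigma\in\mathcal G_{\rm tors}$ to an idele $\tilde\sigma=t_{i(\sigma)}y_\sigma$. Here the $t_i$ are as above, $t_1=1$, and $y_\sigma$ is supported at finitely many places other than $v$. Let $S_1$ contain these places and those above $p$. For large $r_{v'}$, where $v'\mid p$ and $v'\ne v$, put
\[
\phi_i=\sum_{i(\sigma)=i}y_\sigma\prod_{v'\ne v}w_{v',r_{v'}}\cdot\varphi .
\]

Suppose $\theta_\ff\equiv0\bmod\varpi^j$. Then $\sum_i\phi_i(tt_iw_{v,n})\equiv0$ for all $t$ and all large $n$. Vary one coordinate within its fibre. This shows that each $\phi_i\bmod\varpi^j$ factors through $\Nm$ on the group
\[
D^\circ=\{h\in\widehat D^\times:\Nm h\in F^\times_+F_v^\times\Nm\widehat K^\times\}.
\]
On such functions $U_v$ is divisible by $q_v$. But $U_v\phi_i=\alpha_v\phi_i$, so $\phi_i\equiv0$ on $D^\circ$.

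The group $D^\circ$ contains $w_{\fl,1}$ for split $\fl$. Hence $\sum_\sigma\varphi_{r,\fc}(t\tilde\sigma)\equiv0\bmod\varpi^j$ for all $t$ and large $r$. The group $\mathcal G_{r,\fc}$ is a disjoint union of translates of the set $\{\tilde\sigma\}$, and this set maps to zero in $\Gamma\times\Z/p^m$. So the image of $\Theta_{\ff,\fc}$ is divisible by $\varpi^j$.

If $\theta_\ff=0$, then $\phi_1$ vanishes on $D^\circ$. Since $\ff$ has no CM by $K$, this forces $\phi_1=0$. On the other hand, the $\sigma$ with $i(\sigma)=1$ form the torsion subgroup of the quotient of the ideles away from $v$ by $\widehat F^\times$ and the local units away from $p$. This is a product of local groups, so $\phi_1$ is a pure tensor. At a prime ramified in $K$, its factor is a sum of spherical vectors for two different maximal compact subgroups. At $v'\mid p$ with $v'\ne v$, it is a sum of sections supported on small disjoint balls of ${\bf P}^1(F_{v'})$, taken modulo constants in the Steinberg case. Both are nonzero, a contradiction.
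\end{proof}

\topic{Variation of the weight.}
We use a small disc in the Hida family through $\ff$; see \cite{Wi} and \cite[\S12.7]{Nek1}. It gives a representation of $G_F$, free of rank two over $\cO[[Y]]$, with the following properties for a suitable $n_0$. Let $k=2+2(p-1)p^{n_0}Y$ with $Y\in\Z_{\geq0}$.
\begin{itemize}
\item The specialization at $k$ is a lattice $\sT_k$ in the representation $V_k$, of determinant $\epsilon$, attached to a newform $\pi_k$ of parallel weight $k$ and trivial character. We have $\sT_2=\sT$, and $V_k|_{G_K}$ is absolutely irreducible.
\item For $v\mid p$ there is a stable line $V_{k,v}^+=\epsilon^{k/2}\unr(\alpha_{k,v})$ with $\alpha_{k,v}$ a unit. If $k>2$, then $\pi_{k,v}$ is unramified and $|\alpha_{k,v}|=q_v^{(k-1)/2}$.
\item These lines, and the inertia invariants at $v\nmid p$, are specializations of direct summands over $\cO[[Y]]$.
\end{itemize}

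Fix a tame $\psi$ and a finite order character $\chi_0$ of $\Gamma$. Disegni \cite[Theorem A]{Di} constructs a meromorphic $p$-adic Rankin--Selberg $L$-function, regular at the self-dual classical points. Restrict it to our disc. We obtain $\mathcal A,\mathcal D\in\Lambda[[Y]]$, with specializations $\mathcal A_k,\mathcal D_k$ and $\mathcal D_2(\chi_0)\ne0$, such that for all finite order $\chi$
\begin{equation}\label{dis}
\mathcal A_k(\chi)=c_k\,\mathcal D_k(\chi)\prod_{w\mid p}\gamma\big(V^+_{k,w}\otimes\psi\chi\epsilon^{k/2-1}\big)^{-1}
L^{(p)}\big(\tfrac{k-1}2,\pi_{k,K}\otimes\psi\chi\big),
\end{equation}
with $c_k\neq0$.

The root number of a character of $K_v^\times/F_v^\times$ is $\pm1$, because its inverse is its conjugate. So the product of $\gamma$-factors is $\doteq1$. By \eqref{wald} and Lemma \ref{measures},
\begin{equation}\label{weight2}
\mathcal A_2\sim\mathcal D_2\,\theta_{\ff,\psi}^2 .
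\end{equation}
For $k\ge8$ the Euler product in \eqref{dis} converges, and the $\gamma$-factors are finite and nonzero. Hence $\mathcal A_k(\chi_0)\ne0$ if $k\geq 8$ is $p$-adically close to $2$.

\section{Selmer groups}

Let $R$ be a complete noetherian local $\cO$-algebra with finite residue field. Let $\Sigma$ be a finite set of places of $K$ away from $p$. Let $\mathsf M$ be the twist of some $\sT_k$, or of the Hida family, by an $R$-valued character unramified outside $p$ and $\Sigma$.

Fix two inert places $w_0,w_1\nmid p\N$. Let $C_\Sigma(\mathsf M)$ be the Selmer complex \cite{Nek1} over $K$ with these local conditions:
\begin{itemize}
\item $R\Gamma(K_w,\mathsf M_w^+)$ at $w\mid p$;
\item zero at $w_0$;
\item no condition at $w_1$ and at the places of $\Sigma\smallsetminus\{w_0\}$;
\item the unramified condition elsewhere.
\end{itemize}
For the modules used below, the local cohomology at $w_0$ and $w_1$ is killed by a power of $p$. These two places serve only to make the next statement true integrally.

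The complex $C_\Sigma(\mathsf M)$ is perfect, commutes with base change, and has Euler characteristic zero. Over the residue field, its $H^0$ vanishes because of $w_0$. Its $H^3$ vanishes because of $w_1$, by Poitou--Tate duality. It is therefore represented by a square matrix
\[
M:R^N\longrightarrow R^N\qquad\text{in degrees }1,2 .
\]
For a fixed residual representation, $N$ is bounded in terms of $\#\Sigma$. Put $\Delta_\Sigma(\mathsf M)=\det M$. Adding a place $w$ to $\Sigma$ multiplies $\Delta_\Sigma(\mathsf M)$ by
\begin{equation}\label{euler}
\det\big(1-\Fr_w^{\rm geom}\mid(\mathsf M^*(1))^{I_w}\big).
\end{equation}
This holds up to a unit of $R[1/p]$, and up to a unit of $R$ if $\mathsf M$ is unramified at $w$ and $w\ne w_0,w_1$. It follows from the exact triangle comparing the two complexes.

For a tame $\psi$, with $\Sigma$ the set of places dividing its conductor, put
\[
W_k=\sT_k\otimes(\psi\bchi)^{-1}\epsilon^{1-k/2},\qquad \Delta_{k,\psi}=\Delta_\Sigma(W_k),\qquad\Delta_{\ff,\psi}=\Delta_{2,\psi}.
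\]
The $\Delta_{k,\psi}$ are specializations of one element of $\Lambda[[Y]]$. Write $C=C_\emptyset(\sT\otimes\bchi^{-1})$ and $\Delta_\ff=\Delta_{\ff,1}$.

\begin{proposition}\label{selmer}
We have $\Delta_\ff\ne0$. The module $X(\ff,K_\infty)$ is torsion, and $\Delta_\ff$ generates its characteristic ideal in $\Lambda[1/p]$. For each prime $\fQ$ of $\Lambda$, the minimal number of generators of $H^2(C)_\fQ$ is even.
\end{proposition}

\begin{proof}
By Lemma \ref{mu} and \eqref{wald}, $L(\frac12,\pi_K\otimes\chi)\neq0$ for some $\chi$ ramified at all $v\mid p$. Under Hypothesis \ref{hyp}(iii), \cite[Theorem A]{Nek2} says that this implies $H^1_f(K,V\otimes\chi^{-1})=0$. That group is the $H^1$ of the fibre of $C$ at $\chi$. So $\Delta_\ff(\chi)\ne0$.

It follows that $H^2(C\otimes\Lambda^\vee)=0$, and that the dual of $H^1(C\otimes\Lambda^\vee)$ has characteristic element $\Delta_\ff$. Up to groups killed by a power of $p$, this $H^1$ and Greenberg's group both differ from the strict Selmer group only above $p$. The respective differences are the kernel and the cokernel of $\Fr_w-1$ on the cotorsion modules $H^0(I_w,\sT/\sT^+_w\otimes\bchi^{-1}\otimes\Lambda^\vee)$. Kernel and cokernel have the same characteristic ideal. Replacing $\bchi$ by $\bchi^{-1}$ changes nothing, as one sees by applying $c$.

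Finally, Nekov\'a\v r's generalized Cassels--Tate pairing, twisted by $c$, is a nondegenerate skew-symmetric $\Lambda_\fQ$-bilinear pairing on the torsion module $H^2(C)_\fQ$ \cite[\S\S10.3, 10.7]{Nek1}. As $2$ is a unit in $\Lambda_\fQ$, this module is a direct sum of two isomorphic modules.
\end{proof}

\section{The deformation argument}

In this section we deduce Theorem \ref{main} from the following lower bound.

\begin{theorem}\label{lower}
Let $\fg$ be a newform satisfying Hypothesis \ref{hyp} with the same $\N^-$ as $\ff$. Let $\psi$ be a tame character for both forms, with $\theta_{\ff,\psi}\ne0$.
\begin{itemize}
\item[(a)] We have $\theta_{\ff,\psi}^2\mid\theta_{\fg,\psi}\,\Delta_{\ff,\psi}$.
\item[(b)] If a prime $\fQ$ lies in the kernel of a finite order character of $\Gamma$, then $\ord_\fQ\Delta_\ff\ge2\ord_\fQ\theta_\ff$.
\end{itemize}
\end{theorem}

\begin{proof} See \S8. \end{proof}

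\topic{Auxiliary characters.}
We need a supply of quadratic characters of $F$ and of tame characters of $K$.

\begin{lemma}\label{nu}
There are infinitely many quadratic characters $\nu$ of $F$ with these properties: $\nu$ is trivial at the places dividing $\infty\N^-d_{K/F}$; it is unramified and nontrivial at each $v\mid p$; and it ramifies at exactly one prime, which splits in $K$.
\end{lemma}

\begin{proof}
Take $F(\sqrt\beta)$, where $\beta$ is a totally positive generator of a prime ideal, lying in the required unit square classes at the places dividing $2p\N^-d_{K/F}$. The product formula for the character of $K/F$, applied to $\beta$, shows that $(\beta)$ splits in $K$.
\end{proof}

Let $S_0$ be a finite set of primes of $F$ containing $S_1$, $w_0$, $w_1$ and the divisors of $p\N d_{K/F}$. Put $K'_m=K(\mu_{p^m},(\cO_{K,S_0}^\times)^{1/p^m})$ and $K'=\bigcup K'_m$.

Let $\fL$ be a prime of $K$ outside $S_0$, split over $F$ and split completely in $K_m'$. Choose a surjection $\log:(\cO_K/\fL)^\times\to\Z/p^m$. Let $h_K$ be the class number of $K$, and $e_K$ the number of roots of unity in $K$. For $x\in\widehat K^\times$ write $x^{h_K}=ay$, with $a\in K^\times$ and $y\in\widehat\cO_K^\times$, and put
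\[
\lambda_\fL(x)=e_K\log\big((y/\bar y)_\fL\big).
\]
This is a well-defined anticyclotomic homomorphism. It is unramified outside $\fL\overline\fL$ and trivial on $K_v^\times$ for $v\in S_0$. It sends suitable tame generators at $\fL$ and $\overline\fL$ to $\pm h$, where $h=h_Ke_K$.

\begin{lemma}\label{image}
{\rm(a)} The field $K'(V)\cap K_\infty$ is finite over $K$.

{\rm(b)} Some element of $G_{K'K_\infty}$ acts on $V$ as a nontrivial unipotent element.

{\rm(c)} We have $H^1(\Gal(K'K_\infty(V)/K),V\otimes\chi)=0$ for every character $\chi:\Gamma\to\cO^\times$.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the $\Q_p$-Lie algebra of the image of $G_F$ in $\GL(V)$. Since $\ff$ has no CM, $V$ is an absolutely irreducible $\mathfrak g$-module. So $\mathfrak g$ is reductive with scalar centre. Inertia above $p$ supplies an element of $\mathfrak g$ with eigenvalues $1$ and $0$. Hence $\mathfrak g=\Q_p\oplus\mathfrak g'$ with $\mathfrak g'$ semisimple. By irreducibility, the adjoint action of this element has eigenvalue $1$ on $\mathfrak g'$. Thus $\mathfrak g'$ contains a nonzero nilpotent element. This gives (b), because $K'K_\infty/K$ is solvable.

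The group $G_K$ acts by $\epsilon$ on $\Gal(K'(V)/K(V))$. So a homomorphism $\Gal(K'(V)/K)\to\Z_p$ kills this subgroup, and then factors through $\det V$. It cannot be anticyclotomic unless it is zero. This gives (a).

For (c), the Kummer subgroup has no nonzero equivariant map to $V\otimes\chi$. By (a), the quotient $\Gal(K_\infty(V)/K)$ has a central element acting by a scalar different from $1$.
\end{proof}

\topic{Equality away from trivial zeros.}
Put $\delta(\ff)=\Delta_\ff/\theta_\ff^2$. Call a prime $\fQ$ \emph{exceptional} if $G_{K_w}$ acts trivially on $(V/V_w^+)\otimes\bchi^{-1}$ modulo $\fQ$ for some $w\mid p$. Then $\fQ$ contains $\gamma-1$ for all $\gamma$ in the inertia group at $w$. That group has rank $[F_v:\Q_p]$, where $v$ lies below $w$. So there are no exceptional primes if all these local degrees exceed $1$.

\begin{proposition}\label{generic}
If $d\ge2$ and $\fQ$ is not exceptional, then $\ord_\fQ\delta(\ff)=0$.
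\end{proposition}

\begin{proof}
Choose $\nu$ as in Lemma \ref{nu}, ramified at a prime outside $S_0$. Put $\fg=\ff\otimes\nu$.

\emph{Step 1: a point on $\fQ$.} By Weierstrass preparation, $\Lambda/\fQ$ is finite free over $\cO[[\Gamma']]$ for some direct summand $\Gamma'\cong\Z_p^{d-1}$ of $\Gamma$. So the characters $x$ of $\Gamma$ that kill $\fQ$ and have finite order on $\Gamma'$ are Zariski dense in the zero locus of $\fQ$. Fix a basis element $\gamma_1$ of $\Gamma'$. Write $W=V\otimes x^{-1}$ and $\mathsf S=H^1(C\otimes_xL)$. By Proposition \ref{selmer}, we can choose such an $x$ with these properties:
\begin{itemize}
\item $x^2\ne1$, and $H^0(K_w,W/W^+_w)=0$ for all $w\mid p$;
\item $n=\dim\mathsf S$ is even;
\item $\gamma_1-x(\gamma_1)$ does not divide $\theta_\ff\theta_\fg\Delta_\ff$.
\end{itemize}
Then $\mathsf S\subset H^1(K,W)$. We show that $\delta(\ff)$ is a unit at $x$. If $n=0$, then $\Delta_\ff$ is a unit at $x$, and so is $\theta_\ff$ by Theorem \ref{lower}(a) with $\fg$ replaced by $\ff$. So assume $n>0$.

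\emph{Step 2: the primes.} By Lemma \ref{image} there is $g\in G_{K'}$ that acts on $V$ as a nontrivial unipotent element, and whose image $\gamma\in\Gamma$ is a nontrivial power of $\gamma_1$ with $x(\gamma)=1$.

The representations $W$ and $W^c\cong W^*(1)$ are absolutely irreducible. They are not isomorphic, since $x^2\ne1$. By Lemma \ref{image}(c), the image of the evaluation homomorphism
\[
G_{K'K_\infty(V)}\longrightarrow\Hom(\mathsf S,W)\oplus\Hom(\mathsf S^c,W^c)
\]
spans the target, and so is Zariski dense. Multiplying $g$ by suitable elements of this group, we get $g_1,\dots,g_{n/2}$ with the following property. Let $g'$ run over the $n$ elements $g_i$ and $cg_ic$. Then evaluation of cocycles is an isomorphism
\begin{equation}\label{basis}
\mathsf S\xrightarrow{\ \sim\ }\bigoplus_{g'}W/(g'-1)W\cong L^n .
\end{equation}
Applying $c$ gives the same statement for the dual Selmer group $\mathsf S^c$. Since $\nu$ ramifies outside $S_0$, we may also assume $\nu(g_i)=-1$.

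For each $m$, choose by Chebotarev's theorem primes $\fL_{i,m}$ above distinct split primes of $F$. We take them split completely in $K'_m$, with arithmetic Frobenius elements tending to $g_i$ as $m\to\infty$. Let $\Sigma_m$ consist of these primes and their conjugates. Let $\fc_m$ be the product of the primes below them, and put $\lambda_m=\sum_i\lambda_{\fL_{i,m}}$.

\emph{Step 3: patching.} Put $R=\Lambda[[Z]]$ and $R_m=R/((1+Z)^{p^m}-1)$. Let $\bchi_m=\bchi\cdot(1+Z)^{\lambda_m}$. Consider $\bchi_m(\Theta_{\ff,\fc_m})$, $\bchi_m(\Theta_{\fg,\fc_m})$, and matrices of a fixed size $N$ representing $C_{\Sigma_m}(\sT\otimes\bchi_m^{-1})$. By compactness, along a subsequence they converge to $\vartheta_\ff,\vartheta_\fg\in R$ and to a matrix $M$ over $R$. Put $\nabla=\det M$. The relations \eqref{norm} and \eqref{euler} give, at $Z=0$,
\begin{equation}\label{zero}
\vartheta_\ff\sim(\gamma-1)^n\theta_\ff,\qquad
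\vartheta_\fg\sim(\gamma+1)^n\theta_\fg,\qquad
\nabla\sim(\gamma-1)^{2n}\Delta_\ff .
\end{equation}
The first of these holds up to a unit of $\Lambda$. By Lemma \ref{mu}, $\vartheta_\ff=\varpi^{\mu(\theta_\ff)}\vartheta$ with $\vartheta\in R$. By \eqref{zero}, $\vartheta\notin(\varpi,Z)$.

Let $\zeta$ be a $p$-power root of unity with $\zeta^h\ne1$. For large $m$, the character $\zeta^{\lambda_m}$ is tame of conductor $\fc_m$. Apply Theorem \ref{lower}(a) to it, and let $m\to\infty$ using Lemma \ref{measures}(b). We find that $\vartheta^2$ divides $\vartheta_\fg\nabla$ at $Z=\zeta-1$. This divisibility is integral, since $\vartheta\notin(\varpi,Z)$. For the same reason, $R/(\vartheta^2)$ is a product of copies of $\cO[[Z]]$. An element of it vanishing at infinitely many $\zeta-1$ is zero. The same argument applies with $\ff$ in place of $\fg$. Hence
\begin{equation}\label{div}
\vartheta_\ff^2\mid\vartheta_\fg\nabla,\qquad\vartheta_\ff\mid\nabla .
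\end{equation}

\emph{Step 4: the determinant.} Let $\widehat R$ be the completed local ring of $R[1/p]$ at the point $(x,Z=0)$. It is regular, and $\gamma-1$ and $Z$ belong to a regular system of parameters. We claim that
\begin{equation}\label{key}
\nabla\ \text{ divides }\ Z^n\ \text{ in }\ \widehat R/(\gamma-1).
\end{equation}

Consider a place of $\Sigma_m$ of norm $q$, with arithmetic Frobenius $\Fr$ and tame generator $\iota$. Local cohomology there is computed by a complex $\mathsf M\to\mathsf M^2\to\mathsf M$. A $1$-cochain is the pair $(y,z)$ of its values at $\Fr$ and $\iota$, and its differential is
\[
(\iota^q-1)y-(\Fr-1-\iota-\dots-\iota^{q-1})z .
\]
Represent the localization maps by maps of complexes, and refine the subsequence so that they and the local actions converge. In the limit $q=1$, and $\iota$ acts by $1+t=(1+Z)^{\pm h}$. In a suitable basis of $V$, $\Fr$ acts by $(1+u)\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ with $u\in(\gamma-1,Z)$. We obtain linear maps $y,z,e:R^N\to V\otimes R$ with
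\[
eM=ty-(\Fr-1)z .
\]
Compose with the row vector $(u,-1-u)$, whose product with $\Fr-1$ is $(u^2,0)$. Doing this at all $n$ places gives a matrix identity
\begin{equation}\label{matrix}
{\bf b}M={\bf t}\,{\bf y}-{\bf u}^2{\bf z}.
\end{equation}
Here ${\bf b},{\bf y},{\bf z}$ are $n\times N$ matrices, and ${\bf t},{\bf u}$ are diagonal. At the point $x$, the map ${\bf y}$ is up to sign evaluation at Frobenius in $\bigoplus W/(g'-1)W$.

We check that ${\bf y}$ maps the kernel of $M(x)$ on $L^N$ isomorphically onto $L^n$. Fix $j$ and take $m$ large. The kernel $H_j$ of $M(x)$ modulo $\varpi^j$ is $H^1(C_{\Sigma_m}\otimes_x\cO/\varpi^j)$. Its subgroup of classes unramified at $\Sigma_m$ is $H^1(C\otimes_x\cO/\varpi^j)$. Pair a class of $H_j$ with a fixed integral basis of $\mathsf S^c$. The local terms outside $\Sigma_m$ are killed by a fixed power of $p$. By global reciprocity and \eqref{basis} for $\mathsf S^c$, the ramified parts of the class at $\Sigma_m$ are killed by a power of $p$ independent of $j$.

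So $H^1(C\otimes_x\cO/\varpi^j)$ has bounded index in $H_j$. By \eqref{basis}, a fixed integral multiple of ${\bf y}$ maps $H_j$ to $(\cO/\varpi^j)^n$ with bounded kernel and cokernel. Letting $j\to\infty$ proves the assertion.

Over $\widehat R$ we may now split off an acyclic summand, so that $N=n$ and ${\bf y}$ is invertible. Modulo $\gamma-1$, the entries of ${\bf u}^2$ are divisible by $Z^2$, while the diagonal entries of ${\bf t}$ are unit multiples of $Z$. Taking determinants in \eqref{matrix} gives \eqref{key}.

\emph{Step 5: conclusion.} By \eqref{key}, a divisor of $\nabla$ in $\widehat R$ that does not lie in $(\gamma-1,Z)$ is a unit. By \eqref{zero} and Step 1, $\vartheta_\fg\notin(\gamma-1,Z)$. So $\vartheta_\fg$ is prime to $\nabla$, and therefore to $\vartheta_\ff$. Now \eqref{div} gives $\nabla=\vartheta_\ff^2\,\delta'$ with $\delta'\in\widehat R$.

By \eqref{zero}, $\delta'|_{Z=0}$ is a unit times $\delta(\ff)$. By Step 1, it is not divisible by $\gamma-1$. Hence $\delta'$ is a unit, and $\delta(\ff)$ is a unit at $x$.
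\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{selmer}, we must show $\delta(\ff)\sim1$. Choose $\nu_1,\nu_2$ as in Lemma \ref{nu}, ramified at distinct primes not dividing $\N$. Put $\nu_0=1$ and $\ff_i=\ff\otimes\nu_i$. These forms satisfy Hypothesis \ref{hyp}.

For $i<j$, the forms $\ff_i$ and $\ff_j$ have a common base change $\ff_{ij}$ to the totally real field $F_{ij}$ cut out by $\nu_i\nu_j$. It satisfies Hypothesis \ref{hyp} for $KF_{ij}$. Indeed, the primes of $\N^-$ split in $F_{ij}$. For (iii), adjust the given element by inertia at the prime where $\nu_j$ ramifies.

Restriction maps the Iwasawa algebra over $KF_{ij}$ to $\Lambda$. Up to association, it sends $\Delta_{\ff_{ij}}$ to $\Delta_{\ff_i}\Delta_{\ff_j}$, by Shapiro's lemma. It sends $\theta_{\ff_{ij}}^2$ to $\theta_{\ff_i}^2\theta_{\ff_j}^2$, by \eqref{wald} and Lemma \ref{measures}(a).

All $v\mid p$ are inert in $F_{01}$ and $F_{02}$, so there are no exceptional primes over these fields. Proposition \ref{generic} gives
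\[
\delta(\ff_0)\delta(\ff_1)\sim1,\qquad\delta(\ff_0)\delta(\ff_2)\sim1 .
\]
Over $F_{12}$ it shows that $\delta(\ff_1)\delta(\ff_2)$ is supported on primes containing some $\gamma-1$ with $\gamma\ne1$. Hence so is $\delta(\ff_0)^2$. At such a prime, both $\delta(\ff_0)$ and $\delta(\ff_1)$ have nonnegative order, by Theorem \ref{lower}(b). Their product is a unit, so both orders are zero.
\end{proof}

\begin{proof}[Proof of the corollaries]
For Corollary \ref{integral}, specialize $\Delta_\ff\sim\theta_\ff^2$ to $K_{\mathfrak p^\infty}$. Condition (PO) says that $\alpha_v^2\not\equiv1$ for $v\mid p$. So the local terms in the proof of Proposition \ref{selmer} vanish, and the stabilization factors at $v\ne\mathfrak p$ are units. This gives the conjecture up to a power of $\varpi$. Both $\mu$-invariants vanish by \cite{Hu,Xie}.

For Corollary \ref{converse}, we have $|\alpha_v|=q_v^{1/2}$. So the $\gamma$-factors in \eqref{dis} are finite and nonzero, and the fibre of $C$ at $\chi^{-1}$ computes $H^1_f(K,V\otimes\chi)$. Use \eqref{weight2} with $\chi_0=\chi^{-1}$.
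\end{proof}

\section{Hermitian modular forms}

Let $G=GU(2,2)$ be the group of $g\in\GL_4(K)$ preserving $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ up to a similitude $\varsigma(g)\in F^\times$. Let $U=\ker\varsigma$. These groups act on row vectors, with basis $e_1,\dots,e_4$. Write $(g_3\ g_4)$ for the two lower blocks of $g$. Let $P$ be the Siegel parabolic subgroup, and $\Her$ the space of Hermitian $2\times2$ matrices. Put
\[
n(X)=\left(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right),\qquad t_y=\diag(y,y,1,1),\qquad m(z)=\bar z^{-1}t_{\Nm z}\in U\quad(z\in K^\times).
\]
Rescale the standard additive character of $\A_F/F$ by a totally positive element, so that the result $\e$ has conductor $\cO_v$ for $v\mid p$.

For even $k$, holomorphic forms $E({\sf z},g)$ of weight $k$, with $g\in G(\A_f)$, are defined by the factor
\[
j(\gamma,{\sf z})=\prod_{v\mid\infty}\det(\gamma_v)^{k/2}\det(\gamma_{3,v}{\sf z}_v+\gamma_{4,v})^{-k}.
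\]
They have expansions $\sum_{T\ge0}{\sf a}(T,g)\,\e(\tr T{\sf z})$. Put $\mathcal C=G(\A_f^p)\times P(\cO_{F,p})$. A form is \emph{integral} if ${\sf a}(T,g)\in\overline\Z_p$ for all $T$ and all $g\in\mathcal C$. Congruences refer to these coefficients. We use the same terms for $U$. Let $U_r\subset U(\cO_{F,p})$ be the group of elements congruent to some $n(X)$ modulo $p^r$.

Hecke operators away from $p$ act on the variable $g$. For $v\mid p$ and $z\in\cO_{K,v}\cap K_v^\times$, put
\[
U_zE(g)=|z|_K^{4-k}\sum_{X\in\Her(\cO_v)/\Nm z}E(g\,n(X)m(z)).
\]
Approximate $z$ at $p$ by $z_0\in K^\times$. Each coefficient of $U_zE$ on $\mathcal C$ is then a coefficient of $E$ on $\mathcal C$, multiplied by the $k$-th power of the $p$-adic unit $(|z|_K\Nm_{K/\Q}z_0)^{-1}$. So all these operators preserve integrality. They also preserve congruences modulo $p^M$ between forms whose weights agree modulo $2(p-1)p^M$. A form is \emph{ordinary} if it is fixed by the projector $\lim U_p^{n!}$.

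\topic{Lifting cusp forms.}
The following is the standard lifting property of cuspidal forms on the ordinary locus. It is due to Hida \cite{Hi} for unramified $p$; see also \cite[Lemma 6.1]{HLTT}. Lan \cite{Lan} provides the geometry for all $p$.

\begin{proposition}\label{lift}
Let $E$ be an integral form on $U$ of weight $k$ and level $U^pU_r$, with $U^p$ neat. Suppose that its coefficients at singular $T$ vanish modulo $p^M$. Then $E$ is congruent modulo $p^M$ to an integral cusp form of the same level and of some weight $k'\ge k$, with $k'\equiv k\bmod 2(p-1)p^M$.
\end{proposition}

\begin{proof}
Our forms are sections of $\omega^{k/2}$ on components of a PEL Shimura variety, where $\omega$ is the Hodge line bundle. We use three results of \cite{Lan}.
\begin{itemize}
\item The ordinary locus of level $U^pU_r$ has a smooth partial toroidal compactification, whose boundary $\partial$ is a relative normal crossings divisor (Theorem 5.2.1.1).
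\item Its partial minimal compactification is open in a projective model on which $\omega$ is ample. Modulo $p^M$ it is open and closed in the affine locus where the Hasse invariant is invertible (Theorem 6.2.1.1 and \S6.3).
\item The higher direct images of $\omega^{k/2}(-\partial)$ on the partial minimal compactification vanish (Theorem 8.2.1.2).
\end{itemize}
The cusps of the ordinary locus are those given by $\mathcal C$. By the $q$-expansion principle, $E$ defines a section of $\omega^{k/2}(-\partial)$ modulo $p^M$ on the connected components containing a cusp. Extend it by zero to the others. By the third result, the direct image of this sheaf commutes with reduction modulo $p^M$. Multiply the section by a high and sufficiently divisible power of the Hasse invariant, which has $q$-expansion $1$ modulo $p^M$. By the second result, the product extends to the projective model and lifts to characteristic zero.
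\end{proof}

\topic{Galois representations.}
We combine base change to $\GL_4$ \cite{Mok}, the constancy of the semisimplified parameter on local Arthur packets \cite{Moe}, and the results of \cite{CH,Ca} for $\GL_n$.

\begin{theorem}\label{galois}
Let $\Pi$ be a cuspidal representation of $U(\A_F)$ generated by a holomorphic form of even weight $k'\ge8$. There is a continuous semisimple $\sigma_\Pi:G_K\to\GL_4(\overline\Q_p)$ with these properties.
\begin{itemize}
\item[(i)] It is unramified at $w\nmid p$ where $K/F$ and $\Pi$ are unramified. If such a $w$ is split, then $L_w(s,\sigma_\Pi)=L(s+\frac12,\Pi_w)$.
\item[(ii)] At $w\mid v\mid p$ it is de Rham, with the Hodge--Tate weights of $\epsilon^{k'/2}$, $\epsilon^{k'/2-1}$, $\epsilon^{2-k'/2}$, $\epsilon^{1-k'/2}$. Its semisimplified Weil representation is the twist by $|\cdot|^{1/2}$ of the one attached to the cuspidal support of $\Pi_v$.
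\end{itemize}
\end{theorem}

\begin{lemma}\label{ordinary}
Suppose that $\Pi$ contains a nonzero ordinary form. Then the $U_z$ act on all such forms through one character ${\sf u}:K_p^\times\to\overline\Z_p^\times$. For $w\mid p$, the restriction $\sigma_\Pi|_{G_{K_w}}$ has a two-dimensional subrepresentation $\sigma^+_w$ with the weights of $\epsilon^{k'/2}$ and $\epsilon^{k'/2-1}$. Its determinant is ${\sf u}_w\epsilon^{k'-1}$.
\end{lemma}

\begin{proof}
The ordinary vectors of $\Pi_v$ map isomorphically onto a direct summand of its normalized Jacquet module for $P$. Let $\Xi$ be an irreducible quotient of this summand. It is a representation of $\GL_2(K_v)$ with central character ${\sf u}|\cdot|_K^{k'-2}$, where ${\sf u}$ takes unit values. Moreover $\Pi_v$ embeds in $\mathrm{Ind}\,\Xi$.

So the Weil representation of $\sigma_\Pi$ at $w$ has a two-dimensional piece of determinant ${\sf u}_w|\cdot|^{k'-1}$. The Newton polygon therefore meets the Hodge polygon at abscissa $2$, where the latter has a vertex. Hence this piece consists of the strictly smallest slopes and is weakly admissible. It gives $\sigma_w^+$.

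By the geometric lemma, the other constituents of the Jacquet module of $\mathrm{Ind}\,\Xi$ involve the larger slopes. So the summand is $\Xi$ itself, and the $U_z$ act by scalars.
\end{proof}

\section{Construction of the Eisenstein series}

Fix $\fg$ and $\psi$ as in Theorem \ref{lower}, and a weight $k\ge8$ in the Hida family of $\ff$. Put $a=k/2$. For a finite order character $\chi$ of $\Gamma$, write $\kappa=\psi\chi$. Let $\varphi'_{r,\fc}$ be the vectors of \S2 for $\fg$, where $\fc$ is the conductor of $\psi$.

Choose a totally positive $\tau\in F$, a unit above $p$, such that
\[
D=\left\{\begin{pmatrix}x&y\\-\tau\bar y&\bar x\end{pmatrix}:x,y\in K\right\}.
\]
Here $K$ is the diagonal subalgebra and $\Nm=\det$. Put $T=\diag(\tau,1)$ and $T[\eta]=\eta T\eta^*$. Embed $D^\times$ in $P$ by $\imath(h)=\diag(h,ThT^{-1})$. Conjugation by $\imath(h)$ fixes the character $n(X)\mapsto\e(\tr TX)$. The maps $\xi(h)=e_1h$ and $\eta(h)=e_1ThT^{-1}$ identify $D$ with $K^2$, and
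\begin{equation}\label{forms}
T[\eta(h)]=\tau\Nm h,\qquad \mathrm{Tr}_{K/F}\big(\eta(h')\xi(h)^*\big)=\mathrm{trd}(h\bar h').
\end{equation}
Let $S$ be a finite set of primes of $F$ generating the narrow class group. We require it to contain the primes above $p$, and those where $K$, $\pi_k$, $\fg$, $\psi$, $\e$ or $T$ is ramified. We may assume that $\xi$ identifies the maximal orders of \S2 with $\cO_{K,v}^2$ for $v\mid p$ and for $v\notin S$.

Let $Q\subset G$ be the stabilizer of the line $Ke_3$. An element ${\sf q}\in Q$ multiplies $e_3$ by some $u\in K^\times$. It acts on $e_3^\perp/Ke_3$ by an element of $GU(1,1)$, with image $h_{\sf q}\in\mathrm{PGL}_2(F)$. Consider smooth sections $\phi=\otimes\phi_v$ on $G(\A_f)$, valued in the finite part of $\pi_k$, with
\[
\phi({\sf q}g)=\kappa(u)\,|\varsigma({\sf q})/\Nm u|^a\,\pi_k(h_{\sf q})\phi(g).
\]
View their values as holomorphic Hilbert cusp forms. The Klingen series
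\[
E({\sf z},g)=\sum_{\gamma\in Q(F)^+\backslash G(F)^+}j(\gamma,{\sf z})\,\phi(\gamma g)\big((\gamma{\sf z})_{22}\big)
\]
converges absolutely because $k>6$. Its coefficient at $(\diag(0,t),g)$ is the $t$-th Fourier coefficient of $\phi(g)$.

If $\pi_{k,v}$ is unramified, realize it as the unnormalized induction of $\left(\begin{smallmatrix}y&*\\0&1\end{smallmatrix}\right)\mapsto|y|^b$, with $\mathrm{Re}\,b=\frac12$. For $v\mid p$ take $q_v^{a-b}=\alpha_{k,v}$. Evaluation at $1$ turns $\phi_v$ into a scalar function with
\begin{equation}\label{borel}
\phi_v(\beta g)=\kappa(u)|\varsigma(\beta)/\Nm u|^a|\varsigma(\beta)/\Nm u'|^b\phi_v(g)
\end{equation}
for $\beta\in P$ with $\beta_4=\left(\begin{smallmatrix}u&0\\ *&u'\end{smallmatrix}\right)$. In local calculations we let $(a,b)$ vary in ${\bf C}^2$.

\topic{Sections away from $p$.}
For $v\notin S$ take the normalized spherical section. Let $w'\in U(F)$ send $e_3$ to $e_1$ and $e_1$ to $-e_3$, and fix $e_2$ and $e_4$. Put $N'=\{n(X):X_{22}=0\}$.

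For $v\in S$ with $v\nmid p$, choose a small lattice $N_0'\subset N'(F_v)$. Choose also a small compact slice $\mathcal U\subset D_v^\times$ through $1$, transversal to $K_v^\times$. The product map $Q(F_v)\times w'N'_0\times\imath(\mathcal U)\to G(F_v)$ is an open embedding. Let $\phi_v$ be supported on its image. On $w'N_0'\imath(\mathcal U)$, let it equal a fixed vector on which the Whittaker functional is nonzero. These choices are independent of $\chi$.

\topic{Sections above $p$.}
Let $v\mid p$ and $q=q_v$. Choose $r\geq1$ with $\kappa$ trivial on $\cO_{v,r}^\times$. Let $\Phi$ be the characteristic function of $\eta(U_0(v^r))\subset K_v^2$, divided by $\vol(\cO_{v,r}^\times)$. Put
\begin{gather*}
{\sf s}(\eta)=\int_{K_v^\times}\Phi(u\eta)\kappa^{-1}(u)|u|_K^{a-b}d^\times u,\qquad
s(\gamma)=|\det\gamma|_K^{-b}\,{\sf s}(e_1\gamma)\quad(\gamma\in M_2(K_v)),\\
\phi_v(g)=|\varsigma(g)|^{a+b}\int_{\Her(\cO_v)}s(g_3X+g_4)\,dX .
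\end{gather*}
The function ${\sf s}$ does not depend on $r$, since $U_0(v^r)=\cO_{v,r}^\times B(\cO_v)$.

The last integral converges for $\mathrm{Re}\,a<\mathrm{Re}\,b<0$, and defines a smooth function satisfying \eqref{borel}. It is the standard intertwining operator for $P$ applied to a section supported on the big cell. So it continues rationally in $q^{-a}$ and $q^{-b}$. By the rank one factorization, its poles lie where $q^{1-2b}=1$, $q^{3-2a}=1$ or $\mathrm{Re}(a+b)=2$. Our point is not among them, because $q^{1-2b}=\alpha_{k,v}^2q^{1-k}$ is not a $p$-adic unit.

Changes of variable in the integral show that $\phi_v$ is fixed by $n(\Her(\cO_v))$, by $\imath(U_0(v^r))$ and by $t_y$ for $y\in\cO_v^\times$. They also give
\[
\sum_{X\in\Her(\cO_v)/\varpi_v}\phi_v(g\,n(X)t_{\varpi_v})=q^{4-a-b}\phi_v(g).
\]
For $g\in P(\cO_v)$, this says that the vector $\phi_v(g)\in\pi_{k,v}$ lies on the ordinary $U_v$-eigenline. It is therefore ${\sf s}(e_1g_4)$ times a fixed vector. The number ${\sf s}(e_1g_4)$ is either zero or $\kappa(u)$, for a unit $u$ depending only on $g$.

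\begin{proposition}\label{eis}
Let $E(\chi)$ be the resulting Klingen series. Its level away from $p$ is independent of $\chi$, and it has these properties.
\begin{itemize}
\item[(a)] Its Hecke eigenvalues at split places outside $S$ correspond, as in Theorem \ref{galois}(i), to $V_k\oplus\kappa\epsilon^{k/2-1}\oplus\kappa\epsilon^{2-k/2}$.
\item[(b)] For $v\mid p$, the operator $U_z$ acts on it by $\kappa(z)\alpha_{k,v}^{\ord_v\Nm z}$.
\item[(c)] After one rescaling independent of $\chi$, each coefficient on $\mathcal C$ at a singular matrix has the form $c_0\chi(\gamma_0)$. Here $c_0\in\overline\Z_p$ and $\gamma_0\in\Gamma$ are independent of $\chi$.
\end{itemize}
\end{proposition}

\begin{proof}
Parts (a) and (b) are read off from the sections. For (c), an element of $\mathrm{SL}_2(\cO_{K,(p)})$ moves a singular matrix to $\diag(0,t)$. So we must consider the Fourier coefficients of $\phi(g)$ for $g\in\mathcal C$. By the Iwasawa decomposition, $\phi(g)$ is a $p$-adic unit times $\kappa(u)\pi_k(h){\sf v}$. Here $h\in\mathrm{PGL}_2(\A_f^p)$, the vector ${\sf v}$ lies in a finite set, and $u,h,{\sf v}$ do not depend on $\chi$. The prime-to-$p$ translates of a Hilbert modular form have uniformly bounded denominators.
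\end{proof}

\section{Bessel periods}

For $r$ large, and for forms $E$ fixed by $\imath(U_0(p^r))$ and of our fixed tame level, put
\[
\mathcal B(E)=\vol(U_0(p^r))^{-1}\int_{D^\times\widehat F^\times\backslash\widehat D^\times}{\sf a}(T,\imath(h))\,\varphi'_{r,\fc}(h)\,dh,
\]
where $U_0(p^r)=\prod_{v\mid p}U_0(v^{r_v})$. This is a finite sum with weights of bounded denominator. By weak approximation, we can take representatives with $h_p=1$. So $\mathcal B$ is $p$-adically bounded on integral forms, uniformly in $r$.

\begin{theorem}\label{bessel}
If $S$ is large enough, then
\[
\mathcal B(E(\chi))\doteq\frac{\theta_{\fg,\psi}(\chi)}{L^S(\frac{k-1}2,\pi_{k,K}\otimes\psi\chi)} .
\]
\end{theorem}

\begin{proof}
The cosets $Q(F)\backslash G(F)$ are the isotropic lines. Those inside $\langle e_3,e_4\rangle$ contribute only to singular coefficients. The others have representatives $w'n\,\imath(\gamma)$, with $n\in N'(F)$ and $\gamma\in K^\times\backslash D^\times$. Unfolding gives
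\[
{\sf a}(T,g)=c_\infty\sum_{\gamma\in K^\times\backslash D^\times}\prod_{v\nmid\infty}\cW_v(\imath(\gamma)g),
\]
where, writing ${\sf W}_v$ for the Whittaker functional,
\[
\cW_v(g)=\int_{N'(F_v)}{\sf W}_v\big(\phi_v(w'n(X)g)\big)\,\e(-\tr TX)\,dX .
\]
At each real place, the factor of $c_\infty$ is a Gaussian integral in $X_{12}$, followed by $\int{\sf z}_{11}^{1-k}\e(-\tau{\sf z}_{11})\,dX_{11}$. It is nonzero and independent of $\chi$.

Let $\mathcal P(\varphi')=\int_{K^\times\widehat F^\times\backslash\widehat K^\times}\kappa(t)\varphi'(t)\,dt$. Then $\mathcal P(\varphi'_{r,\fc})/\vol(U_0(p^r))$ is a fixed nonzero multiple of $\theta_{\fg,\psi}(\chi)$. Unfolding once more reduces us to the integrals
\[
I_v=\int_{K_v^\times\backslash D_v^\times}\cW_v(\imath(h))\,\mathcal P(h\varphi')\,dh,
\]
where $\varphi'$ has the same component at $v$ as $\varphi'_{r,\fc}$. We show that each $I_v$ is a scalar times $\mathcal P(\varphi')$, and find how the scalar depends on $\chi$.

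When $\pi_{k,v}$ is unramified, we express ${\sf W}_v$ by the Jacquet integral. For $\mathrm{Re}\,a\gg\mathrm{Re}\,b\gg0$ this gives
\begin{equation}\label{jacquet}
(1-q^{-2b})\,\cW_v(\imath(h))=\int_{\Her(F_v)}\phi_v(g_{h,X})\,\e(-\tr TX)\,dX ,
\end{equation}
where $g_{h,X}$ has lower blocks $(h\ \ hX)$ and similitude $\Nm h$. The identities derived from \eqref{jacquet} continue analytically to our point. We drop $v$ from the local fields, and write $\xi=\xi(h)$.

\emph{Case 1: $v\in S$ and $v\nmid p$.} The function $\cW_v\circ\imath$ is supported on $K^\times\mathcal U$, and is a nonzero constant on $\mathcal U$. So the scalar is nonzero and independent of $\chi$.

\emph{Case 2: $v\notin S$ is inert.} Here $\kappa_v=1$. The $(K^\times,\GL_2(\cO_v))$-double cosets are the Cartan double cosets modulo the centre. So $\cW_v\circ\imath$ is a spherical Hecke function. It acts on $\varphi'$ by a scalar $c_v$ independent of $\chi$.

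\emph{Case 3: $v\notin S$ is split.} Identify $\Her(F)$ with $M_2(F)$, and put $H(X)=[\cO_v^2+\cO_v^2X:\cO_v^2]$. The spherical section is given by
\[
\phi_v(g_{h,X})=\frac{|\Nm h|^{a-b}H(X)^{-2b}}{L(a-b,\kappa_v)}\int_{K^\times}1_{\cO_K^4}(u\xi,u\xi X)\,\kappa^{-1}(u)|u|_K^{a-b}d^\times u .
\]
Therefore
\[
L(a-b,\kappa_v)\,I_v=\int_{D^\times}{\sf J}(h)\,|\Nm h|^{a-b}\,\mathcal P(h\varphi')\,dh,
\]
where ${\sf J}$ is supported on the maximal order, and there
\[
(1-q^{-2b})\,{\sf J}(h)=\sum_{X\bmod\cO_v,\ \xi X\in\cO_K^2}H(X)^{-2b}\,\e(-\tr TX).
\]
After a change of basis, $T=1$ and $\xi=(\xi_1,\xi_2)$ with $\xi_i\in\cO_v^2$. The condition on $X$ says that $\xi_1X$ and $X\xi_2^t$ are integral, and $|\Nm h|=|\xi_1\xi_2^t|$. Put $\rho=q^{1-2b}$ and $l=\ord\Nm h$. We claim that
\[
{\sf J}(h)=\frac{1-\rho^{l+1}}{1-\rho},\qquad1,\qquad\text{or}\quad1-\rho,
\]
according as two, one or none of the $\xi_i$ are primitive.

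If both are primitive, then $X$ runs over the multiples of one primitive matrix of rank one and trace $\pm\xi_1\xi_2^t$. The sum is then the usual divisor sum. Suppose instead that $\xi_2$, say, is imprimitive. Use the identity
\[
\zeta_v(2b)\zeta_v(2b-1)H(X)^{-2b}=\sum_{{\sf L}}[\cO_v^2:{\sf L}]^{-2b},
\]
where ${\sf L}$ runs over the lattices in $\cO_v^2$ with ${\sf L}X\subset\cO_v^2$. For fixed ${\sf L}$, the admissible $X$ form a group. It is trivial if ${\sf L}+\cO_v\xi_1=\cO_v^2$. Otherwise it contains $\varpi_v^{-1}$ times an idempotent of rank one, so the character sum vanishes. The remaining sum over ${\sf L}$ is $\zeta_v(2b-1)$ if $\xi_1$ is primitive, and $1$ if not. This proves the claim.

Summing geometric series now gives
\[
\sum_{u}|u|_K^{2b-1}\,{\sf J}(u^{-1}h)=\frac{1-\rho^{l+1}}{1-\rho}
\]
for every $h\in D^\times$ in the maximal order, where $u$ runs over $(\cO_K\cap K^\times)/\cO_K^\times$. The right side is a spherical Hecke function. Integrate against $|\Nm h|^{a-b}\mathcal P(h\varphi')$. We get
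\[
L(a-b,\kappa_v)L(a+b-1,\kappa_v)\,I_v=c_v\,\mathcal P(\varphi'),
\]
with $c_v$ independent of $\chi$. The product on the left is $L_v(\frac{k-1}2,\pi_{k,K}\otimes\kappa)$.

Absolute convergence gives $\sum_{v\notin S}|c_v-1|<\infty$. So $\prod_{v\notin S}c_v\ne0$ when $S$ is large.

\emph{Case 4: $v\mid p$ and $\kappa_v$ is ramified.} The function $X\mapsto\phi_v(g_{h,X})$ is $|\Nm h|^{a-b}$ times the convolution of $1_{\Her(\cO_v)}$ with $|\det X|^{-2b}{\sf s}(\xi X)$. We compute its Fourier transform as a distribution near $T$. Pairing with a test function gives a rational function of $q^{-a}$ and $q^{-b}$. So we may work in the region $\mathrm{Re}\,a<\mathrm{Re}\,b<0$.

Write $\xi=(x_1,x_2)\in K^2$ and $\eta_0=(-\bar x_2,\bar x_1)$, so that $T[\eta_0]=\Nm h$. Use the coordinates
\[
X=x\,\eta^*\eta+x'\eta_0^*\eta_0,\qquad x,x'\in F,\quad\xi\eta^*=1 .
\]
Then $\xi X=x\eta$, $\det X=xx'$ and $dX=|x|^2dx\,dx'd\eta$. Also ${\sf s}(x\eta)=|x|^{2b-2a}{\sf s}(\eta)$, because $\kappa$ is trivial on $F^\times$. The Fourier transform of $|x|^{z-1}$ is $\Gamma_q(z)|x|^{-z}$, where $\Gamma_q(z)=(1-q^{z-1})/(1-q^{-z})$. The support of ${\sf s}$ is compact modulo scalars, and $T[\eta]\ne0$ on it. Hence \eqref{jacquet} equals
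\[
\Gamma_q(3-2a)\Gamma_q(1-2b)\,|\Nm h|^{a+b-1}\int_{\xi\eta^*=1}{\sf s}(\eta)\,|T[\eta]|^{2a-3}d\eta .
\]
Both $\Gamma_q$-factors are finite and nonzero at our point.

By \eqref{forms}, $T[\eta]$ is a unit on the support of $\Phi$. Inserting the definition of ${\sf s}$ turns the last integral into the left side of
\[
\int_{K^2}\Phi(\eta)\,\kappa^{-1}(\eta\xi^*)|\eta\xi^*|_K^{1-a-b}d\eta
\doteq\int_{K^\times}\widehat\Phi(u\xi)\,\kappa^{-1}(u)|u|_K^{a+b-1}d^\times u .
\]
This relation is Tate's functional equation for the pushforward of $\Phi$ under $\eta\mapsto\eta\xi^*$. Its $\gamma$-factor is $\doteq1$, as noted after \eqref{dis}. By \eqref{forms}, $\widehat\Phi$ is the standard Fourier transform on $D$. Thus
\begin{align*}
I_v&\doteq\int_{D^\times}\widehat\Phi(\xi(h))\,|\Nm h|^{a+b-1}\,\mathcal P(h\varphi')\,dh\\
&\doteq\int_{D^\times}\Phi(\eta(h))\,\mathcal P(h\varphi')\,dh\ \doteq\ \mathcal P(\varphi').
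\end{align*}
The second step is the Godement--Jacquet functional equation \cite{GJ} for the local component of $\fg$, which has trivial central character. Its $\gamma$-factor is independent of $\chi$. It is finite and nonzero because $\mathrm{Re}(a+b-1)\ge7/2$. The third step holds because $U_0(v^r)$ fixes $\varphi'$.
\end{proof}

\section{Eisenstein congruences}

Keep the notation of \S\S6--7, and put $\Gamma_n=\Gamma/\Gamma^{p^n}$. Let $E_n$ be the form with coefficients in $\overline\Q_p[\Gamma_n]$ that specializes to $E(\chi)$ at each character $\chi$ of $\Gamma_n$. Define the ideals of denominators
\[
J_n=\{t\in\Lambda: tE_n\text{ has coefficients in }\overline\Z_p[\Gamma_n]\text{ on }\mathcal C\},\qquad J=\bigcap_nJ_n .
\]
The $J_n$ decrease. They are open, since a classical form has bounded denominators. Put
\[
\omega^+=\psi\bchi\epsilon^{k/2-1},\qquad\omega^-=\psi\bchi\epsilon^{2-k/2}.
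\]
Then $W_k=\sT_k\otimes(\omega^+)^{-1}$. Let $\Delta^S=\Delta_\Sigma(W_k)$, where $\Sigma$ consists of the places above $S$ not dividing $p$.

\begin{proposition}\label{ribet}
Let $\fQ$ be a prime of $\Lambda$ and $e\ge1$. If $J\subset\fQ^e$, then $\Delta^S\in\fQ^e$.
\end{proposition}

\begin{proof}
We follow Ribet's method, in the form given by Bella\"iche and Chenevier \cite[\S\S1.4--1.5]{BC}.

\emph{Step 1: the congruence.} The coefficients of $E_n$ on $\mathcal C$ are, up to units, those of finitely many forms $g\mapsto E_n(gt_y)$ on $U$. Here $y$ is supported at the primes of $S$ away from $p$. These forms have a common neat tame level $U^p$, independent of $n$ and maximal outside $S$.

Let $\Pi$ run over the cuspidal representations containing an ordinary form of tame level $U^p$ and some even weight $k'\geq k$. Let ${\bf T}\subset\prod_\Pi\overline\Z_p$ be the closed $\cO$-algebra generated by the coefficients of the characteristic polynomials of the $\sigma_\Pi$, together with the values of the characters ${\sf d}_w=(\det\sigma^+_{\Pi,w})_\Pi$ for $w\mid p$.

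Choose $M$ with $p^M\in J_n$. By Propositions \ref{eis}(c) and \ref{lift}, $p^ME_n$ is congruent modulo $p^M$ to a cusp form of some weight $k'$. By Proposition \ref{eis}(b), we may take this form to be ordinary. So if a Hecke operator kills the ordinary cusp forms of that weight and level, its eigenvalue on $E_n$ lies in $J_n$. The Hecke algebra of those cusp forms is reduced, by Lemma \ref{ordinary}. It receives a map from ${\bf T}$, by Chebotarev's theorem. Passing to the limit in $n$, we obtain a continuous map
\[
{\bf T}\longrightarrow\Lambda/J .
\]
It sends the characteristic polynomials to those of $V_k\oplus\omega^-\oplus\omega^+$, and ${\sf d}_w$ to $V_{k,w}^+\otimes\omega^+$.

Replace ${\bf T}$ by the local factor through which this map passes. It is reduced, and it is noetherian by \cite[\S3]{Ch}. The map is surjective after inverting $p$. Indeed, determinants give $\cO[[\Gamma^2]]$, and traces then give all of $\Gamma$.

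Let $A$ be the henselization of ${\bf T}$ at the preimage of $\fQ$. Let $I$ be the kernel of $A\to\bar A:=\Lambda_\fQ/\fQ^e$. The ring $A$ is reduced and noetherian. It is a limit of \'etale ${\bf T}[1/p]$-algebras. In each of these, the points lying above the $\Pi$ are Zariski dense; we call them classical points.

Let $\mathcal R$ be the quotient of $A[G_{K,S}]$ by the kernel of the trace. By \cite[Theorem 1.4.4]{BC}, it is a generalized matrix algebra, with idempotents $e_i$ and finite $A$-modules $A_{ij}$. We number the residual constituents so that $\rho_1=V_k$, $\rho_2=\omega^-$ and $\rho_3=\omega^+$. For $\{i,j,l\}=\{1,2,3\}$ and a proper ideal $I'\supset I$, \cite[Theorem 1.5.5]{BC} gives an injection
\begin{equation}\label{ext}
\Hom_A(A_{ij}/A_{il}A_{lj},\,A/I')\hookrightarrow\mathrm{Ext}^1_{\mathcal R/I'}(\rho_j,\rho_i).
\end{equation}
The resulting cocycles are continuous, with values in finitely generated $\Lambda$-modules. This is because the trace pairing embeds the image of ${\bf T}[G_{K,S}]$ in a finite free ${\bf T}$-module.

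\emph{Step 2: the filtration above $p$.} Let $w\mid v\mid p$. We first check that, modulo $\fQ$,
\[
(\psi\bchi)^{\pm1}\ne\epsilon^{k-2}\unr(\alpha_{k,v})\quad\text{on }G_{K_w}.
\]
If $v$ is inert, only the left side is trivial on $F_v^\times$. If $v$ splits and $d\ge2$, the decomposition group of $w$ in $\Gamma$ has rank at least $2$. This is clear if $F_v\ne\Q_p$. Otherwise a generator $\beta$ of a power of $w$ has $\beta/\bar\beta$ of infinite order at another place above $p$. So equality cannot hold modulo a height one prime. If $v$ splits and $F=\Q$, equality would make $\psi\bchi$ an algebraic anticyclotomic Hecke character, hence a unitary one. This contradicts $|\alpha_{k,v}|=p^{(k-1)/2}$.

Consider the four characters of $G_{K_w}$ occurring in $V_k\oplus\omega^-\oplus\omega^+$ modulo $\fQ$. By what we have just seen, $V^+_{k,w}\otimes\omega^+$ differs from the other five products of two of them. At most one of the five ratios has finite order. So a single $g_w\in G_{K_w}$ witnesses all five inequalities.

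By Hensel's lemma, the characteristic polynomial of $g_w$ factors over $A$ as $P^+P^-$, with coprime factors. Here $P^+$ lifts the polynomial of $g_w$ on $V_{k,w}^+\oplus\omega^+$. Let $e^+\in\mathcal R$ be the corresponding idempotent. On a small \'etale neighbourhood, the roots of $P^+$ are the only pair of roots with product ${\sf d}_w(g_w)$. So at its classical points, $e^+$ projects onto $\sigma_w^+$. By density,
\begin{equation}\label{stable}
(1-e^+)\,g\,e^+=0\quad\text{in }\mathcal R,\qquad g\in G_{K_w}.
\end{equation}

\emph{Step 3: $A_{23}=A_{21}A_{13}$.} Otherwise \eqref{ext} gives a nonsplit extension of $\omega^+$ by $\omega^-$ over the residue field. By \eqref{stable}, it splits above $p$. It also splits at the other finite places, because $H^1(K_w,\Q_p(3-k))=0$ for $w\nmid p$. By Poitou--Tate duality, the locally trivial classes in $H^1(G_{K,S},\Q_p(3-k))$ are dual to a subspace of $H^2(G_{K,S},\Q_p(k-2))$. That group vanishes by Soul\'e's theorem \cite{So}, since $k-2\geq2$. This is a contradiction.

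\emph{Step 4: $A_{13}$ is a faithful $A$-module.} Otherwise it vanishes at some minimal prime. By Step 3, this prime contains $A_{31}A_{13}$ and $A_{32}A_{23}$. Then $g\mapsto\tr(e_3g)$ is a character on the corresponding component. At a nearby classical point of that component, it gives a one-dimensional constituent $\xi$ of some $\sigma_\Pi$.

For each $w\mid p$, the value $\xi(g_w)$ is not a root of $P^-$, so $\xi$ occurs in $\sigma_w^+$. Hence every Hodge--Tate weight of $\xi$ is that of $\epsilon^{k'/2}$ or $\epsilon^{k'/2-1}$. At a good split place of norm $q$, its geometric Frobenius eigenvalue therefore has absolute value at most $q^{1-k'/2}\le q^{-3}$. But $\Pi$ is unitary, so these eigenvalues have absolute value at least $q^{-2}$. This is a contradiction.

\emph{Step 5: Selmer classes.} By Step 4, the Fitting ideal of $A_{13}$ is zero. So the $\bar A$-module $A_{13}/IA_{13}$ has zero Fitting ideal, and its length is at least $e$. By Step 3,
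\[
A_{12}A_{23}=A_{12}A_{21}A_{13}\subset IA_{13}.
\]
Thus \eqref{ext} gives a submodule of $H^1(G_{K,S},W_k\otimes\bar A)$ of length at least $e$. By \eqref{stable}, its classes come from $W_{k,w}^+$ at each $w\mid p$. So $H^1(C_\Sigma(W_k)\otimes\bar A)$ has length at least $e$. This length is at most $\ord_\fQ\Delta^S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
We may assume $\theta_{\fg,\psi}\ne0$. Let $k\geq8$ be $p$-adically close to $2$. Let $\mathcal E\in\Lambda[1/p]$ interpolate the inverse Euler factors of $L(\frac{k-1}2,\pi_{k,K}\otimes\psi\chi)$ at the primes of $S$ away from $p$. It is nonzero, and $\Delta^S\sim\mathcal E\Delta_{k,\psi}$ by \eqref{euler}.

For $t\in J$, the values $\mathcal B(tE_n)$ form a bounded measure $\beta_t$ on $\Gamma$. By Theorem \ref{bessel}, \eqref{dis} and Lemma \ref{measures}(a),
\[
\beta_t\,\mathcal E\mathcal A_k\in{\bf C}_p^\times\cdot t\,\theta_{\fg,\psi}\mathcal D_k .
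\]
Rescale $\beta_t$ and apply a continuous $L$-linear projection ${\bf C}_p\to L$. This gives $\mathcal E\mathcal A_k\mid t\,\theta_{\fg,\psi}\mathcal D_k$ for all $t\in J$.

Let $\fQ$ be a prime at which $\mathcal E\mathcal A_k/(\theta_{\fg,\psi}\mathcal D_k)$ has order $e>0$. Then $J\subset\fQ^e$, so $\Delta^S\in\fQ^e$ by Proposition \ref{ribet}. Cancelling $\mathcal E$, we obtain
\begin{equation}\label{final}
\mathcal A_k\mid\mathcal D_k\,\theta_{\fg,\psi}\,\Delta_{k,\psi}.
\end{equation}
Now let $k$ tend $p$-adically to $2$. Lemma \ref{measures}(b) and \eqref{weight2} give (a).

For (b), take $\psi=1$ and $\fg=\ff$. Choose $\mathcal A$ and $\mathcal D$ for a finite order character $\chi_0$ that kills $\fQ$. Then $\mathcal A_k\notin\fQ$, because $\mathcal A_k(\chi_0)\ne0$. So \eqref{final} remains true when $\theta_\ff$ is replaced by its prime-to-$\fQ$ part $\theta'$. In the limit we get $\theta_\ff^2\mid\theta'\Delta_\ff$, which gives (b).
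\end{proof}

\end{document}
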